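\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}

\title{Partitioning matroids into independent transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $M$ be a matroid whose ground set can be covered by $k$ independent sets and is
  partitioned into parts of size at most $k$. Aharoni and Berger conjectured that the ground
  set can be split into $k+1$ independent sets, each meeting every part at most once. We
  prove that $k+5$ such sets suffice for every $k$, and that the conjecture holds exactly
  whenever $k+1$ is prime. In particular, the covering form of Rota's basis conjecture is
  true up to an additive constant: any $n$ disjoint bases of a matroid of rank $n$ can be
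  covered by $n+5$ transversal bases. This improves the bound $(1+o(1))n$ of Montgomery and
  Sauermann. We then turn to two arbitrary matroids, and show that if one can be covered by
  $k$ independent sets and the other by $k/2$, then $k+12$ common independent sets cover
  their ground set.
\end{abstract}

\section{Introduction}

Let $V = V_1 \cup \ldots \cup V_m$ be a partition of a finite set, and suppose that certain
subsets of $V$ are called independent. A \emph{partial transversal}\/ is a set with at most
one element in each part, and it is a \emph{transversal}\/ if it meets every part. When
independence is defined by a graph of maximum degree $\Delta$, the study of independent
transversals goes back to Bollob\'as, Erd\H{o}s and Szemer\'edi \cite{BES}. Haxell \cite{Ha}
proved that parts of size $2\Delta$ guarantee one. Loh and Sudakov \cite{LS} lowered this to
$(1+o(1))\Delta$ for graphs in which each vertex has only $o(\Delta)$ neighbors in any single
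part. They closed their paper with questions of two kinds which will concern us here. Can
the error term be replaced by an absolute constant? And can one partition all of $V$ into
independent transversals, rather than find just one? (For the asymptotic form of the second
question, see the recent paper of Zhang \cite{Zh}.)

The example which shows that the theorem of Loh and Sudakov is tight is a disjoint union of
cliques. These are precisely the graphs whose independent sets form a matroid, and for them
both questions are answered by K\H{o}nig's edge coloring theorem: if all cliques and all
parts have size at most $k$, then $V$ splits into $k$ independent partial transversals. In
this paper we answer both questions at once for an \emph{arbitrary}\/ matroid.

For a loopless matroid $M$ on $V$, let $\chi(M)$ be the least number of independent sets
which cover $V$. Suppose that $\chi(M) \leq k$ and that all $|V_i| \leq k$. The exact analogue
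of K\H{o}nig's theorem is false. Indeed, the edges of $K_4$ can be covered by two forests,
but if the parts are the three perfect matchings, then every spanning tree which is a
transversal is a star, and its complement is a triangle. Aharoni and Berger \cite{AB}
conjectured that $k+1$ independent partial transversals always suffice, and they proved that
$2k$ do. The case $k=2$ was settled by Aharoni, Berger and Ziv \cite{ABZ}.

The best known instance of this problem is Rota's basis conjecture from 1989 (see
\cite{HR}). It asserts that if the parts are $n$ bases of a matroid of rank $n$, then $V$
can be partitioned into $n$ transversal bases. For vectors in characteristic zero, this
holds when $n = p \pm 1$ for an odd prime $p$, by \cite{HR} together with results of Drisko
\cite{Dr} and Glynn \cite{Gl}. For general matroids, Buci\'c, Kwan, Pokrovskiy and Sudakov
\cite{BKPS} found $(1/2-o(1))n$ disjoint transversal bases, and Pokrovskiy \cite{Po} found
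$n-o(n)$ disjoint independent partial transversals of size $n-o(n)$. Recently, Montgomery and
Sauermann \cite{MS} showed that there are $(1-o(1))n$ disjoint transversal bases, and that
$(1+o(1))n$ transversal bases cover $V$. See also \cite{AMPSZ} for algorithmic results. Our
main theorem replaces the error term in the covering problem by a constant, and it does not
require the parts to be bases.

\begin{theorem}
\label{main}
Let $M$ be a matroid with $\chi(M) \leq k$, whose ground set is partitioned into parts
$V = V_1 \cup \ldots \cup V_m$ of size $|V_i| \leq k$. Then $V$ can be partitioned into at
most $k+5$ independent partial transversals. If $k+1$ is prime, then $k+1$ of them suffice.
\end{theorem}

When the parts are $n$ bases of a matroid of rank $n$, every independent partial transversal
extends greedily to a transversal basis. So we obtain the following consequence.

\begin{corollary}
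\label{rota}
Any $n$ disjoint bases of a matroid of rank $n$ can be covered by $n+5$ transversal bases,
and by $n+1$ transversal bases if $n+1$ is prime.
\end{corollary}

The partial transversals themselves form a matroid, so it is natural to replace them by the
independent sets of a second matroid $N$. Write $\chi(M \cap N)$ for the least number of
common independent sets which cover $V$. The general form of the conjecture of Aharoni and
Berger states that $\chi(M \cap N) \leq \max\{\chi(M),\chi(N)\}+1$. They proved the bound
$2\max\{\chi(M),\chi(N)\}$, which Berger and Guo \cite{BG} improved to $\chi(M)+\chi(N)$. We
obtain the conjectured bound up to an additive constant whenever one of the two covering
numbers is at most half of the other.

\begin{theorem}
\label{generalize}
Let $M$ and $N$ be matroids on the same ground set, with $\chi(M) \leq k$ and
$\chi(N) \leq k/2$. Then $\chi(M \cap N) \leq k+12$. If $k$ is prime, then
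$\chi(M \cap N) \leq k$.
\end{theorem}

Our proof has two steps. A rounding argument cuts the problem into three pieces, each with a
prime number of colors. It uses the iterative refinement method of Linhares, Olver, Swamy
and Zenklusen \cite{LOSZ}, with a count in the style of Kir\'aly, Lau and Singh \cite{KLS}.
Each cut costs an additive constant, so it is essential that only two cuts are made. We then
solve the prime case by mapping a join of chessboard complexes to a poset of tuples of flats.
The topological fact needed for this comes from the optimal colored Tverberg theorem of
Blagojevi\'c, Matschke and Ziegler \cite{BMZ}. Equivariant methods were applied to matroids
earlier by B\'ar\'any, Kalai and Meshulam \cite{BKM}, and a theorem of Goldbach type is also
invoked in the recent preprint \cite{char} on Rota's conjecture.

The next section collects the tools that we need. Section \ref{sec:reduce} reduces Theorem
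\ref{main} to the prime case, which is proved in Section \ref{sec:prime}. Section
\ref{sec:generalize} treats two arbitrary matroids, and we end with some remarks and open
problems. All matroids are finite. We write $r_M$ for the rank function of $M$, and $M|X$
and $M/X$ for restriction and contraction. For a vector $y$ we put
$y(X)=\sum_{v \in X} y_v$.

\section{Combinatorial and topological tools}
\label{sec:tools}

We start with two known theorems.

\begin{theorem}
\label{edmonds}
(Edmonds \cite{Ed}) A set $Y$ can be covered by $k$ independent sets of a matroid $M$ if and
only if $|X| \leq k\, r_M(X)$ for every $X \subseteq Y$.
\end{theorem}

\begin{theorem}
\label{goldbach}
(Helfgott \cite{He}) Every odd integer greater than $5$ is a sum of three primes.
\end{theorem}

For large integers the second statement is Vinogradov's theorem, which is enough to give all
of our results for large $k$.

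A \emph{decomposition}\/ of a matroid $M$ on $V$ is a direct sum of matroids, whose nonempty
ground sets partition $V$, such that every independent set of the sum is independent in $M$.
For example, $M$ is a decomposition of itself, and so is $M|X \oplus M/X$ for any nonempty
proper subset $X$. If we replace a summand of a decomposition by a decomposition of that
summand, we again get a decomposition of $M$.

\begin{lemma}
\label{refine}
Let $L$ be a matroid on $U$, let $a \geq 0$, and let $y \in [0,1]^U$ satisfy
$y(Y) \leq a\, r_L(Y)$ for all $Y \subseteq U$. If equality holds for a set $X$, then the
same inequalities hold in each of $L|X$ and $L/X$.
\end{lemma}

\noindent {\bf Proof.}\, This is clear for $L|X$. For $Y \subseteq U \setminus X$ we have
\begin{displaymath}
  y(Y) = y(X \cup Y) - y(X) \leq a\big(r_L(X \cup Y) - r_L(X)\big) = a\, r_{L/X}(Y),
\end{displaymath}
as required. \hfill $\Box$

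\vspace{0.2cm}
To state the topological tool, let $p$ be an odd prime, and suppose that all of the parts
$V_1, \ldots, V_m$ have size exactly $p-1$. Put $n = |V| = m(p-1)$. Let $K$ be the simplicial
complex on $V \times \Z_p$ whose faces are the partial colorings of $V$, with colors in
$\Z_p$, in which no color is repeated within a part. Thus $K$ is a join of $m$ chessboard
complexes, and has dimension $n-1$. The group $\Z_p$ acts on $K$ by shifting all colors.

The following result is a form of the main topological step in \cite{BMZ}. For completeness
we include a proof, based on the degree argument of Vre\'cica and \v{Z}ivaljevi\'c \cite{VZ}.

\begin{proposition}
\label{chessboard}
Let $Q$ be a finite poset on which $\Z_p$ acts by automorphisms, with no fixed element. If
there is an order-preserving equivariant map from the nonempty faces of $K$ to $Q$, then $Q$
contains a chain of $n$ elements.
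\end{proposition}

\noindent {\bf Proof.}\, We use simplicial chains with integer coefficients. Let $S$ be the
complex on $\{1,\ldots,m\} \times \Z_p$ whose faces omit at least one pair $(i,c)$ for each
$i$. It is the join of $m$ copies of the boundary of a $(p-1)$-simplex, and hence a sphere of
dimension $n-1$. Its fundamental cycle $s$ is the join of $m$ copies of
$\partial[0,1,\ldots,p-1]$. Since $p$ is odd, a cyclic shift of the colors is an even
permutation, so $s$ is invariant under $\Z_p$.

For a part $V_i = \{v_1,\ldots,v_{p-1}\}$, define
\begin{displaymath}
  z_i = \sum_{\tau} \mathrm{sgn}(\tau)\,\big[(v_1,\tau(1)),\ldots,(v_{p-1},\tau(p-1))\big],
\end{displaymath}
where $\tau$ runs over all permutations of $\{0,\ldots,p-1\}$. This is a cycle: the face
obtained by deleting $v_j$ arises with opposite signs from $\tau$ and from $\tau$ composed
with the transposition $(0\ j)$. It is also invariant. Let $z$ be the join of
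$z_1, \ldots, z_m$, which is an invariant $(n-1)$-cycle in $K$. The map $(v,c) \mapsto (i,c)$
for $v \in V_i$ induces an equivariant chain map $\pi : C(K) \to C(S)$. Grouping the terms of
$z_i$ by the value of $\tau(0)$, we see that $\pi(z_i) = (p-1)!\,\partial[0,\ldots,p-1]$.
Therefore
\begin{equation}
\label{degree}
  \pi(z) = \big((p-1)!\big)^m s .
\end{equation}

Suppose now that $Q$ has no chain of $n$ elements, so that its order complex has dimension
at most $n-2$. Barycentric subdivision, followed by the given map, yields an equivariant
chain map $C(K) \to C(Q)$ which preserves the augmentation. Since $p$ is prime, $\Z_p$ acts
freely on the nonempty faces of both $K$ and the order complex of $Q$. The reduced homology
of $S$ vanishes below dimension $n-1$. Hence we can construct an equivariant
augmentation-preserving chain map $C(Q) \to C(S)$, by induction on dimension, choosing its
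value on one face from each orbit. Let $\varphi : C(K) \to C(S)$ be the composite. As $C(Q)$
is zero in dimension $n-1$, we have $\varphi(z) = 0$.

The same induction gives equivariant maps $H : C_j(K) \to C_{j+1}(S)$ for $0 \leq j \leq n-2$
such that $\pi - \varphi = \partial H + H \partial$ in these dimensions. Consider the
equivariant map $\psi = \pi - \varphi - H\partial$ on $C_{n-1}(K)$. It satisfies
$\partial \psi = 0$, so all of its values are multiples of $s$, and are in particular
invariant. Since $z$ is invariant and the action is free, $z = \sum_{g \in \Z_p} g z_0$ for
some chain $z_0$. Thus
\begin{displaymath}
  \pi(z) = \psi(z) = \sum_{g \in \Z_p} g\,\psi(z_0) = p\,\psi(z_0).
\end{displaymath}
This contradicts \eqref{degree}, because $p$ does not divide $(p-1)!$. \hfill $\Box$

\section{Reducing to a prime number of colors}
\label{sec:reduce}

The goal of this section is the following statement. It allows us to assume that the number
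of colors is a prime $p$, and that the parts have size at most $p-1$.

\begin{theorem}
\label{three}
Let $k \geq 2$, and let $M$ and $V_1,\ldots,V_m$ be as in Theorem \ref{main}. Then there are
primes $p_1,p_2,p_3$ with $p_1+p_2+p_3 \leq k+5$, and a partition $V = W_1 \cup W_2 \cup W_3$,
such that $\chi(M|W_j) \leq p_j$ and $|W_j \cap V_i| \leq p_j - 1$ for all $i$ and $j$.
\end{theorem}

We deduce this from a lemma which cuts the ground set into two pieces. Its second part will
not be needed until Section \ref{sec:generalize}, but the two parts have the same proof.

\begin{lemma}
\label{split}
\begin{enumerate}[(i)]
\item Let $a,b$ be positive integers. Suppose that $\chi(M) \leq a+b$ and that all
  $|V_i| \leq a+b$. Then there is a partition $V = A \cup B$ such that
  $\chi(M|A) \leq a+1$, $\chi(M|B) \leq b+1$, and $|A \cap V_i| \leq a$ and
  $|B \cap V_i| \leq b$ for all $i$.
\item Let $M_1, M_2$ be loopless matroids on $V$, and let $0 \leq \rho \leq 1$. For $j=1,2$,
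  let $a_j \geq \rho\,\chi(M_j)$ and $b_j \geq (1-\rho)\chi(M_j)$ be integers. Then there is
  a partition $V = A \cup B$ such that $\chi(M_j|A) \leq a_j+1$ and
  $\chi(M_j|B) \leq b_j+1$ for $j=1,2$.
\end{enumerate}
\end{lemma}

\noindent {\bf Proof.}\, In case (i), add coloops to $M$ so that every part has exactly $a+b$
elements, and put $M_1 = M$, $a_1 = a$, $b_1 = b$ and $\rho = a/(a+b)$. In this case the index
$j$ takes only the value $1$.

Let $y \in [0,1]^V$, let $d \geq 0$ be an integer, and let $L$ be a matroid on a set
$U \subseteq V$. With respect to $(y,d)$, we call $L$
\begin{itemize}
\item \emph{safe}\/ if $\{v \in U : y_v > 0\}$ can be covered by $d+1$ independent sets of $L$;
\item \emph{controlled}\/ if $y(X) \leq d\, r_L(X)$ for all $X \subseteq U$;
\item \emph{critical}\/ if it is controlled but not safe, and $y(U) = d\, r_L(U)$.
\end{itemize}
We claim that every critical $L$ satisfies
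\begin{equation}
\label{deficit}
  \sum_{v \in U,\ y_v > 0} (1-y_v) \geq 2 .
\end{equation}
Indeed, the left side is an integer, since $y(U)$ is. Suppose that it is at most $1$, and let
$X$ be a nonempty subset of $\{v \in U : y_v>0\}$. Then $0 < y(X) \leq d\, r_L(X)$, so
$r_L(X) \geq 1$, and therefore $|X| \leq y(X)+1 \leq (d+1) r_L(X)$. By Theorem \ref{edmonds},
$L$ is safe, a contradiction.

A \emph{configuration}\/ consists of a vector $x \in [0,1]^V$ together with two
decompositions $\mathcal{A}_j$ and $\mathcal{B}_j$ of each $M_j$. We require every summand of
$\mathcal{A}_j$ to be safe or controlled with respect to $(x,a_j)$, and every summand of
$\mathcal{B}_j$ to be safe or controlled with respect to $(\mathbf{1}-x,b_j)$. In case (i) we
also require that $x(V_i) = a$ for all $i$. A configuration exists: by Theorem \ref{edmonds},
we may take all $x_v = \rho$ and the trivial decompositions.

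Choose a configuration for which the set $F = \{v : 0 < x_v < 1\}$ is as small as possible,
and subject to this, the total number of summands is as large as possible. It is enough to
show that $F$ is empty. For then we let $A = \{v : x_v = 1\}$ and $B = V \setminus A$. By
Theorem \ref{edmonds}, the elements of $A$ in each summand of $\mathcal{A}_j$ can be covered by
$a_j+1$ independent sets of that summand. Taking unions over the summands gives
$\chi(M_j|A) \leq a_j+1$, and the same argument applies to $B$.

So suppose that $F \neq \emptyset$. Fix the decompositions and the coordinates of $x$ outside
$F$. Consider the polytope in $[0,1]^F$ defined by the inequalities which say that each
summand that is currently not safe is controlled, together with the equations $x(V_i) = a$ in
case (i). Every point of this polytope gives a configuration, because the supports of $x$ and
$\mathbf{1}-x$ can only shrink, and so safe summands remain safe. Replace $x$ by a vertex of
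the polytope. By the minimality of $F$, all of its coordinates in $F$ are still strictly
between $0$ and $1$. In particular, the same summands are safe as before, and our
configuration is still extremal.

In a summand which is not safe, no nonempty proper subset of the ground set can attain
equality in its inequality. Otherwise Lemma \ref{refine} would let us replace this summand by
two controlled ones, increasing the number of summands. Hence the only nontrivial constraints
which hold with equality at $x$ are one for each critical summand and, in case (i), one for
each part meeting $F$. Since $x$ is a vertex, the indicator vectors of these ground sets and
parts, restricted to $F$, must span $\mathbb{R}^F$.

Now we count these vectors. By \eqref{deficit}, the number of critical summands in
$\mathcal{A}_j$ is at most $\frac12 \sum_{v \in F}(1-x_v)$, and the number in $\mathcal{B}_j$
is at most $\frac12 \sum_{v \in F} x_v$. So $M_j$ contributes at most $|F|/2$ vectors, with
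equality only if the ground sets of the critical summands of $\mathcal{A}_j$ cover $F$. In
case (i), each part which meets $F$ does so in at least two elements, as $x(V_i)$ is an
integer. So the parts contribute at most $|F|/2$ vectors, and they also cover $F$.

In both cases we have at most $|F|$ vectors in total. If there are exactly $|F|$, then our
list contains two separate subfamilies, each of which sums to the all-ones vector on $F$, so
the list is linearly dependent. Either way it does not span $\mathbb{R}^F$. This contradiction
shows that $F = \emptyset$. \hfill $\Box$

\vspace{0.2cm}
\noindent {\bf Proof of Theorem \ref{three}.}\, Let $k' \geq 3$ be the odd number in
$\{k,k+1\}$. By Theorem \ref{goldbach}, we can write $k'+4 = p_1+p_2+p_3$ with all $p_j$ prime.
Apply Lemma \ref{split}(i) with $a = p_1-1$ and $b = p_2+p_3-3$, whose sum is $k'$. We obtain
$V = W_1 \cup B$, where $W_1$ has the required properties, every part meets $B$ in at most $b$
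elements, and
\begin{displaymath}
  \chi(M|B) \leq b+1 = (p_2-1)+(p_3-1).
\end{displaymath}
A second application of Lemma \ref{split}(i), to $M|B$ with the numbers $p_2-1$ and $p_3-1$,
produces $W_2$ and $W_3$. \hfill $\Box$

\section{Transversals with a prime number of colors}
\label{sec:prime}

We now prove the following theorem. Applied to each of the three pieces from Theorem
\ref{three}, it gives the bound $k+5$ for $k \geq 2$. Applied with $p=k+1$, it gives the second
assertion of Theorem \ref{main}, which includes the case $k=1$.

\begin{theorem}
\label{prime}
Let $p$ be a prime, and let $M$ be a matroid with $\chi(M) \leq p$, whose ground set $V$ is
partitioned into parts of size at most $p-1$. Then $V$ can be partitioned into $p$ (possibly
empty) independent partial transversals.
\end{theorem}

For $p=2$ every set is a partial transversal, so assume that $p$ is odd. By adding coloops,
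we may also assume that every part has exactly $p-1$ elements. Let $n = |V|$, and let $K$ be
the complex from Section \ref{sec:tools}. For a face $\sigma$ and a color $c \in \Z_p$, write
$\sigma_c$ for the set of elements with color $c$. Each $\sigma_c$ is a partial transversal, so
we are looking for a face with $n$ elements in which all $\sigma_c$ are independent.

The idea is to label each face by the $p$ flats which are spanned by its color classes. If
the face that we seek does not exist, then the labels form a poset which is too short for
Proposition \ref{chessboard}. The one difficulty is that a label may be fixed by $\Z_p$. This
happens when all classes span the same flat, and we first arrange that it happens in only one
way.

\subsection{Removing tight sets}

Apply Lemma \ref{refine} with $y = \mathbf{1}$ and $a = p$, repeatedly, for as long as some
summand has a nonempty proper subset attaining equality. This ends with a decomposition
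$L_1 \oplus \cdots \oplus L_s$ of $M$, with ground sets $U_t$ and rank functions $r_t$, such
that for all $X \subseteq U_t$,
\begin{equation}
\label{strict}
  |X| \leq p\, r_t(X), \quad \mbox{with strict inequality unless $X = \emptyset$ or $X = U_t$.}
\end{equation}
Independent sets of the sum are independent in $M$, so we may assume that $M$ is this direct
sum. By \eqref{strict} there are no loops, and so the empty set is a flat of every $L_t$.

\subsection{No label is fixed}

For each $t$ we define a poset $Q_t$ with elements of two kinds.
\begin{itemize}
\item A \emph{flat label}\/ is a tuple $(F_c)_{c \in \Z_p}$ of flats of $L_t$, where we exclude
  the constant tuples $(F,\ldots,F)$ with $F \neq \emptyset$.
\item A \emph{full label}\/ is a partition $(B_c)_{c \in \Z_p}$ of $U_t$ into $p$ bases of
  $L_t$. There may be no such labels.
\end{itemize}
Flat labels are ordered by inclusion in each coordinate. Every full label lies above every
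flat label, and distinct full labels are incomparable. The least element of $Q_t$ is
$(\emptyset,\ldots,\emptyset)$. The group $\Z_p$ acts on $Q_t$ by shifting coordinates, and
the least element is the only fixed one.

Given a face $\sigma$ of $K$, let $F_c$ be the closure of $\sigma_c \cap U_t$ in $L_t$. If the
tuple $(F_c)$ is a flat label, we call it $\lambda_t(\sigma)$. Otherwise all $F_c$ are equal to
one nonempty flat $F$. Then $F$ contains the $p$ disjoint sets $\sigma_c \cap U_t$, each of
which spans it, so $|F| \geq p\, r_t(F)$. By \eqref{strict}, we must have $F = U_t$ and
$|F| = p\, r_t(F)$. It follows that the sets $\sigma_c \cap U_t$ are bases which partition
$U_t$, and we let $\lambda_t(\sigma)$ be this full label.

The map $\lambda_t$ is equivariant. It is also order-preserving. To see this, let
$\sigma \subseteq \sigma'$. If $\lambda_t(\sigma)$ is a full label, then $\sigma$ already
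colors all of $U_t$, and $\lambda_t(\sigma') = \lambda_t(\sigma)$. If it is a flat label, then
$\lambda_t(\sigma')$ is either a full label or a flat label whose coordinates contain those of
$\lambda_t(\sigma)$.

Let $Q$ be the product poset $Q_1 \times \cdots \times Q_s$ with its least element removed.
Then $\Z_p$ acts on $Q$ with no fixed element. Since $M$ has no loops,
$\lambda = (\lambda_1,\ldots,\lambda_s)$ sends every nonempty face of $K$ into $Q$.

\subsection{Some label is high enough}

Define the height of a label in $Q_t$ to be the sum of the ranks of its $p$ coordinates. This
is strictly increasing on $Q_t$. Indeed, a proper inclusion of flats raises the rank.
Moreover, full labels have height $p\, r_t(U_t)$, while flat labels have smaller height
because $(U_t,\ldots,U_t)$ was excluded. Summing over $t$, we get a strictly increasing
invariant function $h$ from $Q$ to the positive integers. For every nonempty face $\sigma$,
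\begin{equation}
\label{height}
  h(\lambda(\sigma)) = \sum_{c \in \Z_p} r_M(\sigma_c) \leq \sum_{c \in \Z_p} |\sigma_c| \leq n.
\end{equation}

The subposet $\{q \in Q : h(q) \leq n-1\}$ is invariant and has no chain of $n$ elements. By
Proposition \ref{chessboard}, it cannot contain the image of $\lambda$. So there is a face
$\sigma$ for which both inequalities in \eqref{height} are equalities. This means that
$\sigma$ colors all of $V$ and that every $\sigma_c$ is independent, which proves Theorem
\ref{prime}, and with it Theorem \ref{main}. \hfill $\Box$

\section{Two arbitrary matroids}
\label{sec:generalize}

In this section we replace the partition by a second matroid $N$. We encode $N$ by its dual,
and use the parts only to tie each element to its copies in the dual. As before, we begin
with a prime number of colors.

\begin{proposition}
\label{dual}
Let $p$ be a prime. If $\chi(M) \leq p$ and $\chi(N) \leq p/2$, then $\chi(M \cap N) \leq p$.
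\end{proposition}

\noindent {\bf Proof.}\, If $p=2$, then every set is independent in $N$, so let $p \geq 3$.
Since $2\chi(N) \leq p$, there are independent sets $I_1,\ldots,I_p$ of $N$, possibly empty,
which cover each element of $V$ exactly twice. Extend each $I_c$ to a basis $J_c$, using new
parallel copies of the elements that have to be added. This produces a matroid $N^+$ on a set
$W \supseteq V$, with $N^+|V = N$. Each element of $V$ lies in exactly two of the bases $J_c$,
and each element of $W \setminus V$ lies in exactly one.

The complements $W \setminus J_c$ are $p$ bases of the dual of $N^+$. They cover each element
of $V$ exactly $p-2$ times, and each element of $W \setminus V$ exactly $p-1$ times. Form a
matroid $D$ from this dual by replacing each element with that many new parallel copies. Then
the ground set of $D$ is a disjoint union of $p$ bases, and so $\chi(M \oplus D) \leq p$.

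Partition the ground set of $M \oplus D$ as follows. Each $v \in V$ forms a part together with
its $p-2$ copies in $D$. For each $w \in W \setminus V$, the $p-1$ copies of $w$ form a part.
By Theorem \ref{prime}, we can color this ground set with $p$ colors so that each color class
is an independent partial transversal. Counting elements shows that each class meets $D$ in a
basis of $D$. Hence, for each color $c$, the elements of $W$ which have no copy of color $c$
form a basis of $N^+$. This basis contains every $v \in V$ of color $c$, because $v$ lies in
the same part as its copies. Therefore the elements of $V$ with color $c$ are independent in
$N$, as well as in $M$. \hfill $\Box$

\vspace{0.2cm}
\noindent {\bf Proof of Theorem \ref{generalize}.}\, The second assertion is Proposition
\ref{dual}. For the first, it suffices to prove the bound $k+11$ for even $k \geq 2$. For an
even number $\ell$, call a set $Y \subseteq V$ \emph{$\ell$-light}\/ if $\chi(M|Y) \leq \ell$
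and $\chi(N|Y) \leq \ell/2$. Thus $V$ is $k$-light. If $\ell = a+b > 0$, where $a$ and $b$ are
even and nonnegative, then Lemma \ref{split}(ii) with $\rho = a/\ell$ splits any $\ell$-light
set into an $(a+2)$-light set and a $(b+2)$-light set.

By Theorem \ref{goldbach}, write $k+11 = p_1+p_2+p_3$ with primes $p_1 \leq p_2 \leq p_3$. If
$p_1 = 2$, then also $p_2 = 2$ by parity, and we apply Proposition \ref{dual} directly with the
prime $p_3 = k+7$. Otherwise all three primes are odd, and $p_2+p_3 \geq 8$ because their total
is at least $13$. Split $V$ with $a = p_1-3$ and $b = p_2+p_3-8$. Since
$b+2 = (p_2-3)+(p_3-3)$, we can split the second piece again, using these two summands. We
have now partitioned $V$ into three sets, of which the $j$-th is $(p_j-1)$-light. By
Proposition \ref{dual}, the $j$-th set can be covered by $p_j$ common independent sets. This
gives $k+11$ sets in total. \hfill $\Box$

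\section{Concluding Remarks}

\begin{itemize}
\item When $k+1$ is composite, Theorem \ref{main} falls short of the conjecture of Aharoni
  and Berger by up to four colors. If $k+2$ is a sum of two primes, then a single application
  of Lemma \ref{split}(i) is enough, and $k+2$ colors suffice. So Goldbach's conjecture would
  give the bound $k+3$ for all $k$. Reaching $k+1$ will need a new idea, since each piece in
  our proof uses a spare color of its own. The primality of $p$ is needed in Proposition
  \ref{chessboard}, as $(p-1)!$ is divisible by $p$ for all composite $p > 4$.

\item For graphic matroids, Theorem \ref{main} says that if a multigraph is a union of $k$
  forests, and its edges are colored with each color used at most $k$ times, then it can be
  decomposed into $k+5$ rainbow forests. The bound $\chi(M \cap N) \leq k+5$ also holds when
  $N$ is a transversal matroid and $\chi(M), \chi(N) \leq k$. To see this, partition $V$ into
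  $k$ sets which can be matched in the bipartite graph defining $N$, and put two elements in
  the same part if they are matched to the same vertex. The parts have size at most $k$, and
  every partial transversal is independent in $N$.

\item It remains open whether $\chi(M \cap N) \leq k+O(1)$ for all pairs of matroids with
  $\chi(M), \chi(N) \leq k$. By Lemma \ref{split}(ii) and Theorem \ref{goldbach}, it would be
  enough to prove this for prime $k$. The factor $2$ in Theorem \ref{generalize} arises
  because the part containing an element of $V$ must miss one color, so that this element is
  charged to $N$ twice.

\item We have not proved Rota's conjecture itself, and Corollary \ref{rota} concerns covering
  only, since its transversal bases may overlap. It would be very interesting to show that
  there are always $n-O(1)$ \emph{disjoint}\/ transversal bases.
\end{itemize}

\begin{thebibliography}{99}

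\bibitem{AB} R. Aharoni and E. Berger, The intersection of a matroid and a simplicial complex,
\emph{Trans. Amer. Math. Soc.} 358 (2006), 4895--4917.

\bibitem{ABZ} R. Aharoni, E. Berger and R. Ziv, The edge covering number of the intersection of
two matroids, \emph{Discrete Math.} 312 (2012), 81--85.

\bibitem{AMPSZ} S. Arndt, B. Moseley, K. Pruhs, C. Swamy and M. Zlatin, Approximation algorithms
for matroid-intersection coloring with applications to Rota's basis conjecture,
arXiv:2604.03735.

\bibitem{BKM} I. B\'ar\'any, G. Kalai and R. Meshulam, A Tverberg type theorem for matroids, in:
\emph{A Journey Through Discrete Mathematics}, Springer, 2017, 115--121.

\bibitem{BG} E. Berger and H. Guo, Coloring the intersection of two matroids,
\emph{Proc. Amer. Math. Soc.} 153 (2025), 4145--4154.

\bibitem{BMZ} P. Blagojevi\'c, B. Matschke and G. Ziegler, Optimal bounds for the colored
Tverberg problem, \emph{J. Eur. Math. Soc.} 17 (2015), 739--754.

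\bibitem{BES} B. Bollob\'as, P. Erd\H{o}s and E. Szemer\'edi, On complete subgraphs of
$r$-chromatic graphs, \emph{Discrete Math.} 13 (1975), 97--107.

\bibitem{BKPS} M. Buci\'c, M. Kwan, A. Pokrovskiy and B. Sudakov, Halfway to Rota's basis
conjecture, \emph{Int. Math. Res. Not.} (2020), 8007--8026.

\bibitem{Dr} A. Drisko, On the number of even and odd Latin squares of order $p+1$,
\emph{Adv. Math.} 128 (1997), 20--35.

\bibitem{Ed} J. Edmonds, Minimum partition of a matroid into independent subsets,
\emph{J. Res. Nat. Bur. Standards} 69B (1965), 67--72.

\bibitem{Gl} D. Glynn, The conjectures of Alon--Tarsi and Rota in dimension prime minus one,
\emph{SIAM J. Discrete Math.} 24 (2010), 394--399.

\bibitem{Ha} P. Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10
(2001), 345--347.

\bibitem{He} H. Helfgott, The ternary Goldbach conjecture is true, arXiv:1312.7748.

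\bibitem{HR} R. Huang and G.-C. Rota, On the relations of various conjectures on Latin squares
and straightening coefficients, \emph{Discrete Math.} 128 (1994), 225--236.

\bibitem{KLS} T. Kir\'aly, L. C. Lau and M. Singh, Degree bounded matroids and submodular flows,
\emph{Combinatorica} 32 (2012), 703--720.

\bibitem{LOSZ} A. Linhares, N. Olver, C. Swamy and R. Zenklusen, Approximate multi-matroid
intersection via iterative refinement, \emph{Math. Program.} 183 (2020), 397--418.

\bibitem{LS} P.-S. Loh and B. Sudakov, Independent transversals in locally sparse graphs,
\emph{J. Combin. Theory Ser. B} 97 (2007), 904--918.

\bibitem{MS} R. Montgomery and L. Sauermann, Asymptotically-tight packing and covering with
transversal bases in Rota's basis conjecture, arXiv:2508.05601.

\bibitem{Po} A. Pokrovskiy, Rota's basis conjecture holds asymptotically, arXiv:2008.06045.

\bibitem{char} \emph{Rota's basis conjecture in dimension and characteristic $p$}, preprint,
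arXiv:2612.11136.

\bibitem{VZ} S. Vre\'cica and R. \v{Z}ivaljevi\'c, Chessboard complexes indomitable,
\emph{J. Combin. Theory Ser. A} 118 (2011), 2157--2166.

\bibitem{Zh} X. Zhang, An Ore-type degree condition for packing independent transversals,
arXiv:2612.00775.

\end{thebibliography}

\end{document}
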